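\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\Hom}{\operatorname{Hom}}
\nc{\End}{\operatorname{End}}
\nc{\Coh}{\operatorname{Coh}}
\nc{\Stab}{\operatorname{Stab}}
\nc{\Cone}{\operatorname{Cone}}
\nc{\cA}{\mathcal A}\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}
\nc{\cF}{\mathcal F}\nc{\cH}{\mathcal H}\nc{\cK}{\mathcal K}
\nc{\cL}{\mathcal L}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}
\nc{\cP}{\mathcal P}\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}
\nc{\cT}{\mathcal T}\nc{\cU}{\mathcal U}\nc{\cX}{\mathcal X}
\nc{\bB}{\mathbb B}\nc{\bC}{\mathbb C}\nc{\bP}{\mathbb P}
\nc{\bR}{\mathbb R}\nc{\bZ}{\mathbb Z}
\nc{\fh}{\mathfrak h}
\nc{\oU}{\overline{\mathcal U}}

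\begin{document}
\title{On stability manifolds of curves in Calabi--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stability manifold of the category of sheaves supported
on any connected projective curve in a Calabi--Yau surface is connected and
contractible. The curve may be singular or reducible, its components may
have any genus, and its intersection form may be indefinite.
\end{abstract}

\section{Introduction}

Stability conditions on a triangulated category were introduced in
\cite{Br1}, where they were shown to form a complex manifold. For a
Calabi--Yau category, one component of this manifold can often be described
as a covering of a period domain. It is harder to decide whether that
component is contractible, and whether there are others. On a very general
quintic threefold there are infinitely many \cite{No}.

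In dimension two, distinguished components have been described for K3
surfaces in \cite{Br2}, for Kleinian singularities in \cite{Th} and
\cite{Br3}, and for preprojective algebras in \cite{Ik1}; see also \cite{Ka}
for Kodaira curves. Okada \cite[Theorem 4.12]{Ok} proved that the whole
stability manifold is connected for the zero section of the cotangent bundle
of $\bP^1$. For chains of $(-2)$-curves it is connected and simply connected
by \cite{IUU}. The categories of finite ADE quivers are treated in \cite{BT}
and \cite{BDL}, and irreducible fibres of fibred surfaces in \cite{Fib}. For
projective K3 surfaces, Picard rank one is settled by \cite{BB} and
\cite{Ou}, and \cite{FLL} announces contractibility of the distinguished
component in every rank. We know of no earlier determination of the whole
stability manifold for a reducible curve that is not negative definite.

Our main result is the following. \emph{Let $C$ be any connected projective
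curve in a smooth quasi-projective complex surface whose canonical bundle is
trivial on the formal neighbourhood of $C$. Then the stability manifold of
the category of sheaves supported on $C$ is connected and contractible. It
is the product of $\bC$ with the universal cover of an explicit domain
$\Omega$} (Theorems \ref{thm:connected} and \ref{thm:main}). Okada's theorem
is the connectedness statement for $C=\bP^1$. The result applies to all
non-multiple Kodaira fibres and to every connected curve on a projective K3
or abelian surface. The category of a whole K3 surface is not treated here.

We first describe the chambers of one component. We then show that for a
generic stability condition every point has a stable modification.
Connectedness follows by untwisting these modifications, by induction on the
Zariski decomposition of their top cohomology. The last section turns that
induction into a contraction.

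Several ideas are borrowed. The use of top cohomology, of the harmonic
extension of its class, and of the polytope of its subobjects comes from the
proof of the Artin $K(\pi,1)$ conjecture in \cite{OA}. That paper also has a
layer-by-layer argument analogous to Proposition \ref{prop:descent}. Its
local groups are Artin groups of finite type. Ours are of affine type, and
we replace its two-point estimate by Lemmas \ref{lem:fold} and
\ref{lem:wf}. No theorem of \cite{OA} is used. Section \ref{sec:points}
adapts Langton's elementary modifications \cite{La}, \cite{AP}. The complex
in Section \ref{sec:contr} is modelled on that of \cite{Be}.

\subsection{Definitions}

\subsubsection{The category}
Throughout, $X$ is a smooth quasi-projective complex surface and
$C=\bigcup_{i\in I}C_i$ is a connected reduced projective curve in $X$, with
irreducible components $C_i$. We assume that $K_X$ is trivial on the formal
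neighbourhood of $C$. The full subcategory $\cT\subset D^b(\Coh X)$ of objects
supported set-theoretically on $C$ is then $2$-Calabi--Yau. For $J\subset I$,
let $\cT_J$ consist of the objects supported on $C_J=\bigcup_{i\in J}C_i$. We
write $\hom^j=\dim\Hom^j$, and $E\perp F$ if $\Hom^j(E,F)=0$ for all $j$.
This relation is symmetric.

The class of $E$ is $v(E)=(\beta(E),\chi(E))\in\Lambda=\bZ^I\oplus\bZ$, where
$\beta(E)$ is the support cycle. Points have class $\delta=(0,1)$, and
$\chi(E,F)=-\beta(E)\cdot\beta(F)$. By adjunction, a component with $C_i^2<0$
is a smooth rational $(-2)$-curve. We call $J$ \emph{definite} if the
intersection form is negative definite on $\bR^J$. A cycle
$P\in\bR^I$ is \emph{nef} if $P\cdot C_i\geq0$ for all $i$. Its \emph{degree}
is the sum of its coefficients $P_i$.

\subsubsection{Stability manifolds}
The manifold $\Stab(\cT)$ consists of the stability conditions
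$\sigma=(Z,\cP)$ with $Z\colon\Lambda\to\bC$ that have the support property:
for some $c$, we have $\|v(E)\|\leq c|Z(E)|$ for all stable $E$. It carries
the usual action of $\bC$. We use the following standard facts
(\cite[Theorems 1.2 and 7.1]{Br1}, \cite[Section 9]{Br2}).

\begin{itemize}
\item[(S1)] The map $\pi\colon\sigma\mapsto Z$ is a local homeomorphism, and
$c$ can be chosen locally uniformly. Each $\sigma$ extends to a continuous
section of $\pi$ over a ball about $Z$ whose radius depends only on $c$.
\item[(S2)] The stable factors of a set of objects of bounded mass have
finitely many classes. For $\sigma'$ near $\sigma$, the Harder--Narasimhan
(HN) filtrations of these objects are obtained by filtering each
$\sigma$-HN factor inside its category $\cP(\phi)$ according to the phases of
$Z'$.
\end{itemize}

We call $\sigma$ \emph{generic} if $Z(v),Z(v')$ are independent over $\bR$
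whenever $v,v'$ are independent. Generic stability conditions are dense. A
stable object has $\beta^2\geq-2$, with equality exactly when it is
spherical. Non-isomorphic stable objects $E,F$ of the same phase have
$\chi(E,F)=-\hom^1(E,F)$, so they are orthogonal if $\chi(E,F)=0$.

\begin{rmk}
If $I$ is definite, then $K(\cT)=\Lambda$ and the support property is
automatic, so $\Stab(\cT)$ is the manifold considered in \cite{Ok} and
\cite{IUU}. Indeed, stable objects have finitely many cycles $\beta$. This
suffices if $Z(\delta)\neq0$. If $Z(\delta)=0$, two stable objects in
$\cP((0,1])$ with the same $\beta$ have the same phase and $\chi=2$, so they
are isomorphic.
\end{rmk}

\subsubsection{Hearts}
We write $\cA_\sigma=\cP((0,1])$ for the heart, $\cD_\sigma=\cP((0,\infty))$
for the aisle, and $H^j_\sigma$ for the cohomology functors. The following
consequences of the spectral sequence of a heart are in
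\cite[Proposition 2.4, Lemmas 3.1 and 3.3]{Ok}.

\begin{lem}\label{lem:okada}
Let $E\in\cT$.
\begin{itemize}
\item[(a)] For any heart and any $a$, the space
$\bigoplus_j\Hom^1(H^jE,H^{j+a}E)$ is a subquotient of the space of elements
of $\Hom^{a+1}(E,E)$ that induce zero on cohomology.
\item[(b)] For any stability condition, $\hom^1(E,E)\geq\sum\hom^1(A,A)$,
where $A$ runs over the HN factors of $E$.
\end{itemize}
\end{lem}

\subsubsection{Twist functors and the period domain}
Let $G$ be the group generated by the spherical twists \cite{ST} in the line
bundles on the $(-2)$-curves $C_i$. It fixes $\delta$. It acts on cycles
through the Coxeter group $W$ generated by the reflections in these curves.
A \emph{root} is a $W$-translate of a $(-2)$-curve. For definite $J$, let
$G_J$ and $W_J$ be the subgroups given by the curves in $J$.

Put $\fh=\Hom(\bR^I,\bR)$ and $\fh_J=\Hom(\bR^J,\bR)$. For $\omega\in\fh$, let
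$J(\omega)=\{i:\omega(C_i)=0\}$. Set
\[
\fh^+=\{\omega:\omega(C_i)\geq0\text{ for all }i,\ J(\omega)\text{ is definite}\}.
\]
Each $W$-orbit meets $\fh^+$ at most once, and the stabilizer of
$\omega\in\fh^+$ is $W_{J(\omega)}$ \cite[5.13]{Hu}. A \emph{facet of type
$J$} is a $W$-translate of $\{\omega\in\fh^+:J(\omega)=J\}$. For definite $J$,
the set
\[
O_J=W_J\{\omega\in\fh^+:J(\omega)\subset J\}
=\{\omega:\omega(uC_i)>0\text{ for }u\in W_J,\ i\notin J\}
\]
is open and convex, and it maps onto $\fh_J$.

We write a central charge with $Z(\delta)=-1$ as
$Z(\beta,n)=-n+B(\beta)+\sqrt{-1}\,\omega(\beta)$ with $B,\omega\in\fh$, and we
abbreviate $\omega(\beta(E))$ to $\omega(E)$. The period domain is
\[
\Omega=\{(B,\omega):\omega\in W\fh^+,\
B(\alpha)+\sqrt{-1}\,\omega(\alpha)\notin\bZ\text{ for every root }\alpha\}.
\]
An \emph{alcove} in $\fh_J$ is a component of the complement of the
hyperplanes $B(\alpha)\in\bZ$, where $\alpha$ runs over the roots supported on
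$J$.

\section{Chambers and tilts}

\subsection{The geometric chamber}

Let $\cU$ be the set of $\sigma$ with $Z(\delta)=-1$ for which every $\cO_x$,
$x\in C$, is stable of phase $1$. By (S2) it is open in the slice
$Z(\delta)=-1$.

\begin{lem}\label{lem:geom}
If $Z(\delta)=-1$ and all $\cO_x$ are stable, then they have the same phase.
The map $\pi$ identifies $\cU$ with the set of $(B,\omega)$ such that
$\omega(C_i)>0$ for all $i$. On $\cU$ the heart is $\Coh_C(X)$.
\end{lem}
\begin{proof}
Let $\phi_x$ be the phase of $\cO_x$, an odd integer. Let $F$ be stable and
not a shift of a point. If $\phi_x-1<\phi(F)\leq\phi_x$, then stability and
Serre duality give $\Hom^j(F,\cO_x)=0$ for $j\neq0,1$. So near $x$, the object
$F$ is a sheaf, which is zero or pure of dimension one. Hence $\phi_x$ is
locally constant on the support of any such $F$. Each $C_i$ lies in such a
support and $C$ is connected, so $\phi_x$ is constant.

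If $\phi_x=1$, we get $\cA_\sigma\subset\Coh_C(X)$, and the two hearts agree.
Line bundles of very negative degree on $C_i$ show that $\omega(C_i)>0$.
Conversely, for such $(B,\omega)$, slope stability on $\Coh_C(X)$ is a
stability condition. It has the support property because $\omega$ bounds the
norm of effective cycles.
\end{proof}

\begin{lem}\label{lem:boundary}
Let $\sigma\in\oU$ and $J=J(\omega)$. Then $J$ is definite and $Z\in\Omega$. The
category $\cS=\cP(1)\cap\cT_J$ is a heart of $\cT_J$ of finite length. Its
simple objects are spherical, and their classes are the simple affine roots
that define the alcove containing $B|_J$. The other simple objects of
$\cP(1)$ are the points off $C_J$.
\end{lem}
\begin{proof}
All points lie in $\cP(1)$. By (S2), every stable object is a shift of a sheaf
with connected support, and the HN factors of a sheaf are subquotient sheaves
with phases in $[0,1]$. So $\cP(1)$ is the direct sum of the category of
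finite length sheaves off $C_J$ and of hearts of the categories $\cT_{J'}$,
one for each connected component $J'$ of $J$. Fix $J'$.

Let $S$ be simple in that heart, and let $x$ lie in its support. As
$\chi(S,\cO_x)=0$ and $S\not\perp\cO_x$, there is a nonzero map $S\to\cO_x$ or
$\cO_x\to S$. So $S$ is a composition factor of $\cO_x$. The one-dimensional
supports of simple objects cover $C_{J'}$. It follows that no point of
$C_{J'}$ is simple, and that there are finitely many simple objects.

Their Euler matrix has nonpositive entries off the diagonal. It is connected:
otherwise $\cT_{J'}$ would split into two orthogonal parts with disjoint
supports. The multiplicities in $\cO_x$ give a nonzero nonnegative null
vector. Hence the diagonal entries are positive, so equal to $2$, and the
matrix is an affine Cartan matrix. Its null vector represents $\delta\neq0$.
So the simple classes form a basis of $\bZ^{J'}\oplus\bZ\delta$, and $J'$ is
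definite. Finally, $Z$ is negative on this basis, so it vanishes on no affine
root.
\end{proof}

\begin{prop}\label{prop:cover}
The set $\cX=G\cdot\oU$ is connected and open in the slice $Z(\delta)=-1$, and
$\pi\colon\cX\to\Omega$ is a covering. It maps $\oU$ homeomorphically onto
$\{(B,\omega)\in\Omega:\omega\in\fh^+\}$. If $\sigma\in\oU$ has $J(\omega)=\{i\}$
and $k<B(C_i)<k+1$, then the stability conditions near $\sigma$ with
$\omega(C_i)<0$ lie in $T_{\cO_{C_i}(k)}\,\cU$.
\end{prop}
\begin{proof}
We start with the last statement. The simple objects of $\cS$ are
$S=\cO_{C_i}(k)$ and $S'=\cO_{C_i}(k-1)[1]$. For $x\in C_i$, the object
$T_S\cO_x$ is a nonsplit extension with subobject $S'$ and quotient $S$. It is
therefore stable nearby when $\omega(C_i)<0$. For $x\notin C_i$, the object
$T_S\cO_x=\cO_x$ is stable near $\sigma$.

Let $Z_0=(B_0,\omega_0)\in\Omega$ with $\omega_0\in\fh^+$, and put
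$J=J(\omega_0)$. Consider the nonzero classes $v=(\beta,n)$ such that
$\beta^2\geq-2$ and the part $\beta'$ of $\beta$ outside $J$ is effective or
anti-effective. As $J$ is definite, $\|\beta\|$ is bounded by a constant times
$1+\|\beta'\|$. If $\beta'\neq0$, then $|\omega_0(\beta)|$ bounds $\|\beta\|$ up
to a constant. If $\beta'=0$, then $\beta$ is zero or one of finitely many
roots, and $Z_0(v)\neq0$. So $\|v\|\leq c|Z(v)|$ for all these $v$, uniformly
for $Z$ near $Z_0$.

Let $\Phi\in G$, and suppose that a point of $\Phi\oU$ has central charge near
$Z_0$. Then $\Phi$ acts on cycles through $W_J$, so the stable classes at this
point are among those above. By (S1), there is a ball $\bB$ about $Z_0$ in the
slice such that every point of $\cX$ over $\bB$ extends to a section over
$\bB$.

The hyperplanes $\omega(\alpha)=0$, for the roots $\alpha$ of $J$, cut $\bB$
into convex pieces. A section that meets $\Phi\oU$ agrees with $\Phi\oU$ over
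the closure of one piece, by uniqueness of lifts. This proves the assertion
about $\oU$. Crossing walls by the last statement, we see that the whole
section lies in $\cX$. So $\cX$ is open and $\pi$ is a covering. Each generator
of $G$ takes $\oU$ to a set meeting $\oU$, so $\cX$ is connected.
\end{proof}

\subsection{Cells, fans and residues}

\begin{defin}
A \emph{cell of type $J$} is a component of the preimage in $\cX$ of a facet of
type $J$. We write $J(\sigma)$ for the type of the cell containing $\sigma$. A
\emph{chamber} is a cell of type $\emptyset$, that is, a $G$-translate of
$\cU$. A \emph{residue of type $J$} is a component of the preimage of a
$W$-translate of $O_J$.
\end{defin}

The cells of type $J$ in $\oU$ correspond to the alcoves in $\fh_J$. By (S2),
the categories $\cP((0,1))$ and $\cP(1)$ are constant on a cell $y$. So we may
write $\cA_y$, $\cD_y$, $H^j_y$, and $\cS_y$ for the category of Lemma
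\ref{lem:boundary}. A cell is determined by its facet and its heart.

For each definite $J\supset J(\sigma)$, exactly one residue of type $J$ contains
$\sigma$, and these residues increase with $J$. When we work in a residue, we
translate it by $G$ so that it contains $\cU$. Its cells are then the
$G_J$-translates of the cells of $\oU$ with type contained in $J$.

Let $y$ be a cell of type $J$ in such a residue. Consider the $(B,\omega)$ with
$\omega\in O_J$ that satisfy the following condition for each root $\alpha$ of
$J$: if $\omega(\alpha)=0$, then $B(\alpha)$ lies between the same two
consecutive integers as it does on $y$. This is an open subset of $\Omega$. It
retracts linearly onto $\{B_y\}\times O_J$, where $B_y$ is any value of $B$ on
$y$.

Its lift through $y$ is the \emph{fan} $V_y$. The fan has one cell over each
facet in $O_J$, and these are the cells whose closure contains $y$. The preimage
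in $V_y$ of an open subset of $\fh_J$ is homotopy equivalent to that subset. By
(S2), on $V_y$ we have
\begin{equation}\label{eq:fan}
\cD_y\subset\cD_\sigma,\qquad \cS_y\subset\cP((0,2)).
\end{equation}

\begin{lem}\label{lem:tilt}
Let $S$ be a simple object of $\cS_y$. Then $\mu_Sy:=T_S^{-1}y$ is a cell in
the same residue, with aisle $\{F\in\cD_y:\Hom(F,S)=0\}$. Its alcove is the
reflection of that of $y$ in the wall $Z(S)=0$. Its fan contains the part of
$V_y$ where $\omega(S)>0$.
\end{lem}
\begin{proof}
The object $S$ is simple and rigid in $\cA_y$. So for $F\in\cA_y$, the map
$F\to\Hom(F,S)^*\otimes S$ is onto. Hence $T_S^{-1}F$ has cohomology only in
degrees $-1$ and $0$, the former being a multiple of $S$. Also
$\Hom(T_S^{-1}F,S)=\Hom(F,S[-1])=0$. So $T_S^{-1}\cA_y$ is contained in the
tilt $\langle S[1],{}^\perp S\rangle$, and therefore equals it.

Choose a chamber of $V_y$ for which $\beta(S)$ is a simple root, and translate
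it to $\cU$. As $S$ is stable near $y$, it is a line bundle $\cO_{C_i}(k)$, and
$k<B(C_i)<k+1$ on $y$. By Proposition \ref{prop:cover}, $T_S\cU\subset V_y$. So
$T_S^{-1}y\subset\oU$, and it lies over the reflected alcove. Over the region
$\omega(S)>0$, the two fans lift the same connected set, and both contain
$\cU$. So they agree there.
\end{proof}

A \emph{path} is a sequence of cells $y=y_0,\dots,y_m$ with
$y_j=\mu_{S_j}y_{j-1}$. It is \emph{reduced} if all $S_j$ lie in $\cS_y$. We
then write $y_m\preceq y$.

\begin{lem}\label{lem:reduced}
For a reduced path, the following hold.
\begin{itemize}
\item[(a)] The extension closure $\cF$ of the $S_j$ is a torsion-free class in
$\cA_y$, and $\cA_{y_m}=\langle\cF[1],{}^\perp\cF\rangle$. A simple object of
$\cS_{y_m}$ lies in $\cF[1]$ or in $\cS_y$. It lies in $\cS_y$ if it has a
nonzero map to an object of $\cA_y$.
\item[(b)] The classes $v(S_j)$ are distinct. They are exactly the affine roots
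on which $Z$ is negative on $y$ and positive on $y_m$.
\item[(c)] The intersection $V_y\cap V_{y_m}$ is the part of $V_y$ where all
$\omega(S_j)>0$. It is nonempty and is contained in every $V_{y_j}$.
\end{itemize}
Moreover, two cells $y,y'\subset\oU$ of the same type satisfy $y'\preceq y$ if and
only if $B_{y'}(\alpha)>B_y(\alpha)$ for each positive root $\alpha$ that has a
hyperplane $B(\alpha)\in\bZ$ separating their alcoves.
\end{lem}
\begin{proof}
Part (a) follows from Lemma \ref{lem:tilt} by induction on $m$. Each step
crosses a wall from the side that contains $y$, so no wall is crossed twice.
This gives (b).

In (c), one inclusion is Lemma \ref{lem:tilt}. For the other, note that
$S_j\in\cS_y$ and $S_j[1]\in\cS_{y_m}$. So $S_j\in\cP((0,1))$ on
$V_y\cap V_{y_m}$, by \eqref{eq:fan}. The set is nonempty because $B_{y_m}-B_y$
is positive on every $\beta(S_j)$.

In the last statement, necessity follows from (b) and (c). For sufficiency,
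follow a minimal gallery of alcoves. Each step is a tilt at a simple object
whose central charge on $y$ is negative. By (a), that object lies in $\cS_y$.
\end{proof}

\section{Modifications of points}\label{sec:points}

For each $x\in C$, fix a smooth curve germ through $x$ that is not contained in
$C$. Let $L_x$ be its local ring, viewed as a quasi-coherent sheaf on $X$, and
let $t$ be a uniformizer. Put $\cO_x(n)=L_x/t^n$. Its self-extension groups
have dimensions $n,2n,n$. For $F\in\cT$, the space $\Hom^*(F,L_x)$ is
finite-dimensional. So $\hom^*(F,\cO_x(n))$ is bounded independently of $n$.

\begin{defin}
An object $E\in\cT$ is a \emph{modification of $\cO_x$} if there are objects
$E(n)$, $n\geq1$, with the following two properties. First, $E(n)$ is an
iterated extension of $n$ copies of $E$. Second, $E(n)$ is linked to $\cO_x(n)$
by a bounded number of exact triangles, whose third vertices are shifts of
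objects from a fixed finite set.
\end{defin}

\begin{lem}\label{lem:anchor}
Let $E$ be a modification of $\cO_x$. Then $\hom^*(F,E(n))$ is bounded for each
$F\in\cT$, and $\hom^1(E(n),E(n))=2n+O(1)$. We have $v(E)=\delta$, and both
$\Hom(E,\cO_x)$ and $\Hom(\cO_x,E)$ are nonzero. For $\Phi\in G$, the object
$\Phi E$ is again a modification of $\cO_x$.
\end{lem}
\begin{proof}
The long exact sequences give the first assertion. With Serre duality, they
show that $\hom^j(\cO_x(n),\cO_x(n))$ changes by $O(1)$ when either argument, or
both, is replaced by $E(n)$. This gives the second assertion. It also shows that
$\Hom(E(n),\cO_x(n))$ and $\Hom(\cO_x(n),E(n))$ are nonzero for large $n$, which
gives the two nonzero maps. The class $n(v(E)-\delta)$ is bounded, so
$v(E)=\delta$. Finally, $T_S^{\pm1}E(n)$ differs from $E(n)$ by a bounded number
of shifts of $S$.
\end{proof}

\begin{prop}\label{prop:langton}
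If $\sigma\in\Stab(\cT)$ is generic, then every $\cO_x$ has a $\sigma$-stable
modification.
\end{prop}
\begin{proof}
Consider pairs $(L,t)$, where $t$ is an endomorphism of a complex $L$ of
quasi-coherent sheaves and $E=\Cone(t)\in\cT$. Let $A\to E\to A'$ be a
truncation of the HN filtration of $E$. By the octahedral axiom, $t$ factors as
$L\xrightarrow{f}L'\xrightarrow{g}L$ with $\Cone(f)=A$ and $\Cone(g)=A'$. Put
$t'=fg$ and $E'=\Cone(t')$. There is a triangle $A'\to E'\to A$. We call
$(L',t')$ a \emph{flip} of $(L,t)$.

Since $gt'^n=t^ng$, the cones of $t^n$ and $t'^n$ are linked by two triangles
with third vertex $A'$. So for every pair obtained from $(L_x,t)$ by flips, $E$
is a modification of $\cO_x$, with $E(n)=\Cone(t^n)$.

Mass is subadditive in triangles \cite[Proposition 3.3]{Ik2}, so a flip does not
increase the mass of $E$. It does not increase the top phase $\phi^+$. If it
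preserves $\phi^+$, then the new top HN factor is a subobject of the old one.
The dual statements hold for the bottom phase $\phi^-$. By (S2), these phases
and the lengths of the two extreme factors take finitely many values. So we
reach a pair for which no further sequence of flips changes them. If $E$ is
semistable, then it is stable, because $\sigma$ is generic and $\delta$ is
primitive. Suppose that it is not semistable.

Let $\ell$ be the length of the top factor. Flip $n$ times at the top factor.
This factors $t^n$ into $n$ maps whose cones lie in $\cP(\phi^+)$ and have length
$\ell$, followed by $n$ maps whose cones have smaller phases. So the top HN
factor $A(n)$ of $E(n)$ has phase $\phi^+$ and length $n\ell$.

The triangles $E(k)\to E(n)\to E(n-k)$ give left exact sequences
\[
0\to A(k)\to A(n)\to A(n-k)\to0
\]
in $\cP(\phi^+)$. They are exact, by counting lengths. Thus there is a chain
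$A(1)\subsetneq\dots\subsetneq A(n)$, and $A(n)$ maps onto each term. Hence
$\hom^0(A(n),A(n))\geq n$.

By genericity, all classes in $\cP(\phi^+)$ are proportional. Suppose that the
Euler form is positive on them. Then $\cP(\phi^+)$ has a single stable object
$S$, which is spherical. So $A(n)=S^{\oplus n\ell}$ and $\hom^0(S,E(n))\geq n$,
contradicting Lemma \ref{lem:anchor}. Therefore $\chi(A(n),A(n))\leq0$, and
$\hom^1(A(n),A(n))\geq2n$.

The dual argument gives the same bound for the bottom factor of $E(n)$. By Lemma
\ref{lem:okada}(b), $\hom^1(E(n),E(n))\geq4n$. This again contradicts Lemma
\ref{lem:anchor}.
\end{proof}

From now on, fix distinct points $x_i\in C_i$, $i\in I$.

\begin{lem}\label{lem:allpoints}
Suppose that $Z(\delta)=-1$, that all $\cO_{x_i}$ are $\sigma$-stable, and that
every $\cO_x$ has a $\sigma$-stable modification. Then an even shift of $\sigma$
lies in $\cU$.
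\end{lem}
\begin{proof}
Let $E$ be a stable modification of $\cO_x$. It is either a shift of some
$\cO_{x_i}$ or orthogonal to all of them. In both cases its support is finite.
As $E$ is indecomposable, Lemma \ref{lem:anchor} shows that the support is
$\{x\}$. The top cohomology sheaf of $E$ then has a nonzero map to the bottom
one. As $E$ has no negative self-extensions, it is a shifted sheaf. By Lemma
\ref{lem:anchor}, $E=\cO_x$. Now Lemma \ref{lem:geom} applies.
\end{proof}

\section{Top cohomology}

\begin{defin}
A \emph{system of points} is an object $E=(E_1\oplus\dots\oplus E_r)[b]$, where
$r\geq1$, $b\in\bZ$, and the $E_k$ are pairwise orthogonal modifications of
points with $\Hom^{<0}(E_k,E_k)=0$ and $\End(E_k)=\bC$.
\end{defin}

Fix such an $E$. We call $\sigma\in\cX$ \emph{capped} if $E\in\cD_\sigma$. The
capped points form an open union of cells $Y$. If $y\subset Y$, then
$V_y\subset Y$. Put $M_\sigma=H^0_\sigma(E)$. For a capped cell $y$, the tilt
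$\mu_Sy$ is capped exactly when $\Hom(M_y,S)=0$.

\begin{lem}\label{lem:summand}
Let $w=\Phi\cU$ be a capped chamber. Then $b\geq0$. Suppose that $M_w$ is a
direct summand of $E$. If $b>0$, then $M_w=0$. If $b=0$, then each $E_k$ equals
$\Phi\cO_x$, where $\cO_x$ is the point that it modifies.
\end{lem}
\begin{proof}
By Lemma \ref{lem:anchor}, $\Phi^{-1}E_k$ has a nonzero cohomology sheaf in some
degree $\geq0$, and in some degree $\leq0$. All its cohomology lies in degrees
$\leq b$. If $M_w$ splits off, then this cohomology lies either in degree $b$
alone or in degrees $<b$. A sheaf of class $\delta$ is a point, and the claims
follow.
\end{proof}

\subsection{Heights}

For $i\notin J(\sigma)$, translate $\sigma$ and $E$ together so that
$\sigma\in\oU$, and let $m_i(\sigma)\geq0$ be the coefficient of $C_i$ in
$\beta(M_\sigma)$. This is independent of the translation. By (S2), on a residue
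$\cR$ of type $J$, the numbers $m_i$ with $i\notin J$ are constant.

Let $P_\cR$ be the real cycle that has these coefficients outside $J$ and
satisfies $P_\cR\cdot C_i=0$ for $i\in J$. The inverse of a connected Cartan
matrix of finite type has positive entries. So $P_\cR$ is effective. On each
connected component of $J$, its coefficients are all positive or all zero. For
the same reason, $P_\cR$ dominates every nef cycle that it dominates outside
$J$. We call $\cR$ \emph{saturated} if $P_\cR$ is nef.

For a capped cell $y\subset\cR$ of type $J$, let $\Pi_y\subset\bR^J$ be the convex
hull of the finitely many vectors
\[
\beta(M_y/M')-P_\cR,\qquad M'\subset M_y,\quad M'\in\cS_y .
\]
For $\lambda\in\fh_J$, put $h_y(\lambda)=\max_{\Pi_y}\lambda$.

\begin{lem}\label{lem:support}
The convex function $h_y$ is linear on each closed Weyl chamber of $\fh_J$. Let
$w\subset V_y$ be the chamber lying over a given Weyl chamber. Then the value of
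$h_y$ on the $i$-th fundamental coweight of that Weyl chamber is
$m_i(w)-(P_\cR)_i$.
\end{lem}
\begin{proof}
Take $\sigma\in w$ close to $y$. By (S2), $M_w=M_y/M'$, where $M'\in\cS_y$ is a
subobject on which $\omega$ is minimal. The object $M_w$ does not depend on
$\sigma$. So $h_y(\lambda)=\lambda(\beta(M_w)-P_\cR)$ on the Weyl chamber of $w$.
Finally, $P_\cR$ is $W_J$-invariant.
\end{proof}

For $\sigma\in Y$, consider the effective nef cycles $P$ with
$P_i\leq m_i(\sigma)$ for all $i\notin J(\sigma)$. They form a compact set that is
closed under coefficientwise maxima. Let $P(\sigma)$ be the largest one, and call
its degree the \emph{height} of $\sigma$. In a chamber, $P(\sigma)$ is the nef part
of the Zariski decomposition of $\beta(M_\sigma)$, constructed as in \cite{Ba}.

\begin{lem}\label{lem:zariski}
Let $\cR$ be a saturated residue of type $J$, and let $\sigma\in\cR\cap Y$. Then
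$P(\sigma)\leq P_\cR$. Equality fails exactly when $m_i(\sigma)<(P_\cR)_i$ for some
$i\in J\setminus J(\sigma)$.

Every $\sigma\in Y$ lies in a smallest saturated residue with $P_\cR=P(\sigma)$.
The heights lie in a discrete subset of $[0,\infty)$.
\end{lem}
\begin{proof}
The first part follows from the maximality properties of $P_\cR$ and $P(\sigma)$.
For the second, put $P=P(\sigma)$ and
$J^+=J(\sigma)\cup\{i\notin J(\sigma):P_i<m_i(\sigma)\}$. If $P\cdot C_i>0$ for some
$i\in J^+$, we could add a small multiple of $C_i$ to $P$. If $J^+$ were not
definite, the Perron--Frobenius theorem would give a nonzero effective nef cycle
supported on $J^+$, and we could add a small multiple of it. So the residue of
type $J^+$ through $\sigma$ exists, and it has $P_\cR=P$. Any other residue through
$\sigma$ with this property has type containing $J^+$. The coefficients of the
cycles $P_\cR$ are rational with bounded denominators, which gives discreteness.
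\end{proof}

\subsection{Descent}

We call a capped cell $y$ of type $J$ \emph{full} if $m_i(w)>0$ for all $i\in J$
and all chambers $w\subset V_y$.

\begin{lem}\label{lem:finite}
If $y$ is full, then only finitely many capped cells $y'$ satisfy $y'\preceq y$. In
particular, reduced paths of capped cells from $y$ have bounded length.
\end{lem}
\begin{proof}
The fan $V_{y'}$ contains one of the finitely many chambers of $V_y$. Translate
that chamber to $\cU$. By Lemma \ref{lem:reduced}, $B_{y'}(C_i)>B_y(C_i)-1$ for
$i\in J$. The sheaf $M_\cU$ has $C_i$ in its support, so it has a quotient
$\cO_{C_i}(k_i)$. This line bundle is stable on $\cU$, hence semistable on $y'$.
Its phase there is $0$ if $B_{y'}(C_i)>k_i+1$, which is impossible when $y'$ is
capped. So only finitely many alcoves can occur.
\end{proof}

\begin{lem}\label{lem:covered}
Let $\cR$ be a residue of type $J$, and let $\sigma\in\cR\cap Y$. The capped cells
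$y$ of type $J$ with $\sigma\in V_y$ form a nonempty set, on which $\preceq$ is an
upward directed partial order.
\end{lem}
\begin{proof}
Assume $\sigma\in\oU$, and put $K=J(\sigma)$. The cells $y$ with $\sigma\in V_y$ are
the cells of $\oU$ whose alcove restricts to the alcove of $\sigma$ in $\fh_K$.
Lemma \ref{lem:reduced} describes $\preceq$ on them. Moving $\sigma$ in its cell, we
may assume that $B(\alpha)\notin\bZ$ for all roots $\alpha$ of $J$. For large general
$s$, let $y_s$ be the cell with $B_{y_s}=B-s\omega$. It lies above any given finite
set of these cells. It remains to show that $y_s$ is capped for large $s$.

The aisle of $y_s$ contains $\Coh_C(X)[1]$. So it suffices to treat each
$\sigma$-stable factor $F$ of $E$ that is a sheaf. If $F\notin\cD_{y_s}$, then $F$ has
a quotient sheaf $Q$, supported on $C_J$, with
$\chi(Q)<B(\beta(Q))-s\omega(Q)$. Quotients of $F$ have finitely many cycles, and
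$\chi(Q)\geq-h^1(F)$. For large $s$, this forces $\omega(Q)=0$. Then $Z(Q)$ is a
positive real number at $\sigma$, contradicting $F\in\cD_\sigma$.
\end{proof}

\begin{prop}\label{prop:descent}
Let $\cR$ be a saturated residue, and put $P=P_\cR$. Each component of $\cR\cap Y$
contains a chamber $w$ such that either $P(w)\neq P$, or $M_w$ is a direct summand
of $E$. The second case forces $P(w)=0$.
\end{prop}
\begin{proof}
The last sentence holds because summands of $E$ have $\beta=0$. For the rest, we
use induction on the size of the type $J$ of $\cR$. Suppose that some chamber in
the component has $m_i\leq P_i$ for some $i\in J$. If the inequality is strict, we
are done. If not, we pass to the residue of type $J\setminus\{i\}$ through that
chamber, which has the same cycle $P$.

So assume that $m_i>P_i$ for all $i\in J$ and all chambers in the component. Then
each cell $y$ of type $J$ in the component is full. By Lemma \ref{lem:support}, $0$
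lies in the interior of $\Pi_y\subset\bR^J$. Such cells exist, by Lemma
\ref{lem:covered}. We will show that $M_y$ splits off and that $J=\emptyset$.

Call a simple object of $\cS_y$ \emph{active} if it is a composition factor of a
subobject $M'\subset M_y$ with $M'\in\cS_y$. Let $\cK_y$ be the triangulated
subcategory generated by the quotients $M_y/M'$. It contains $M_y$ and all active
objects.

Suppose that $S$ is active and $y'=\mu_Sy$ is capped. Then $\cK_{y'}\subset\cK_y$.
Indeed, let $Q$ be a quotient of $M_{y'}$ by an object of $\cS_{y'}$. Then
$H^{-1}_y(Q)$ is a multiple of $S$, and $H^0_y(Q)$ has the form $M_y/M'$.

Now let $a\leq0$, and suppose that
\begin{equation}\label{eq:orth}
H^j_y(E)\perp\cK_y\quad\text{for all }j<a.
\end{equation}
This holds for $a\ll0$. Let $S$ be an active subobject of $H^a_y(E)$. By
\eqref{eq:orth}, the inclusion lifts to a map $S\to E[a]$. If $S$ were also a
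quotient of $M_y$, the composite $E\to S\to E[a]$ would be nonzero on $H^0_y$. This
is impossible for $a<0$. For $a=0$, it would make $S$ a summand of $E$, because
$\End(E)=\bC^r$. But $\beta(S)\neq0$.

So $\mu_Sy$ is capped. Passing to it leaves the cohomology below degree $a$
unchanged and preserves \eqref{eq:orth}. It replaces $H^a(E)$ by a subobject.
Repeat this step as long as possible. By Lemma \ref{lem:reduced}(a), the resulting
path is reduced. By Lemma \ref{lem:finite}, it ends. So we may assume that
$N=H^a_y(E)$ has no active subobject.

Suppose that $a<0$. A map $M_y\to N$ would lift to a negative self-extension of $E$,
so $\Hom(M_y,N)=0$. An endomorphism of $E$ that vanishes on cohomology is nilpotent,
hence zero. So Lemma \ref{lem:okada}(a) gives $\Hom^1(M_y,N)=0$. For $M'\subset M_y$
in $\cS_y$, we have $\Hom(M',N)=0$. Therefore $\Hom^j(M_y/M',N)=0$ for $j\neq2$, and
\[
\beta(M_y/M')\cdot\beta(N)=-\hom^2(M_y/M',N)\leq0 .
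\]
On the other hand, $P\cdot\beta(N)\geq0$. This is because $P$ is nef and orthogonal
to $J$, while $\beta(N)$ is effective outside $J$.

So the affine function $q\mapsto(P+q)\cdot\beta(N)$ is nonpositive on $\Pi_y$ and
nonnegative at an interior point. It therefore vanishes identically. Hence $N$ is
orthogonal to every $M_y/M'$, and \eqref{eq:orth} holds for $a+1$.

We thus reach $a=0$. By \eqref{eq:orth}, $M_y$ is a direct summand of $E$. It has no
active subobject, so it has no nonzero subobject in $\cS_y$. Hence $\Pi_y$ is a
point, and $J=\emptyset$.
\end{proof}

\begin{cor}\label{cor:untwist}
For any system of points, some $\Phi\in G$ takes each $E_k$ to the point that it
modifies.
\end{cor}
\begin{proof}
Choose the least $b$ for which $Y\neq\emptyset$. It exists by Lemma
\ref{lem:summand}. Take $\sigma\in Y$ of least height, and apply Proposition
\ref{prop:descent} to the residue given by Lemma \ref{lem:zariski}. We get a capped
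chamber $w$ for which $M_w$ is a direct summand of $E$. By the choice of $b$,
$M_w\neq0$. Now Lemma \ref{lem:summand} applies.
\end{proof}

\subsection{Connectedness}

\begin{thm}\label{thm:connected}
The action of $\bC$ gives a homeomorphism $\bC\times\cX\to\Stab(\cT)$. In particular,
$\Stab(\cT)$ is connected.
\end{thm}
\begin{proof}
Let $\sigma$ be generic, and rescale it so that $Z(\delta)=-1$. By Proposition
\ref{prop:langton}, each $\cO_{x_i}$ has a stable modification $E_i$. By Corollary
\ref{cor:untwist} for $E_i$ alone, $\Phi E_i=\cO_{x_i}$ for some $\Phi\in G$. For
$j\neq i$, the support of $\Phi E_j$ contains $x_j$. So $E_j$ is not a shift of $E_i$,
and hence $E_i\perp E_j$. Apply Corollary \ref{cor:untwist} to $\bigoplus E_i$, and
then Lemma \ref{lem:allpoints}. We find that an even shift of $\sigma$ lies in a
chamber.

Now let $\sigma$ be arbitrary. All generic stability conditions near $\sigma$ have a
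stable object of class $\delta$. So $Z(\delta)\neq0$, by (S1), and we normalize
$Z(\delta)=-1$. By (S1), we can choose a generic $\sigma'$ in the slice so close to
$\sigma$ that the following hold.
\begin{itemize}
\item[(i)] The segment from $Z'$ to $Z$ lifts to a path from $\sigma'$ to $\sigma$.
\item[(ii)] $|Z(F)-Z'(F)|<|Z'(F)|/2$ for all $\sigma'$-stable $F$.
\item[(iii)] If $F$ is $\sigma'$-stable, $|Z'(F)|\leq2$ and $\omega'(F)>0$, then
$\omega(F)\geq0$.
\end{itemize}
Condition (iii) can be met because it concerns finitely many classes.

After applying an element of $G$ and an even shift, we have $\sigma'\in\cU$. Each
$C_i$ carries a line bundle $F$ with $|\operatorname{Re}Z'(F)|\leq1/2$, and $F$ is
$\sigma'$-stable. We get $\omega(C_i)\geq0$, from (ii) if $\omega'(C_i)\geq1$ and from
(iii) otherwise. So the path in (i) stays in $\cU$ except possibly at its endpoint.
Thus $\sigma\in\oU$.

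The map is therefore a surjective local homeomorphism. If it were not injective, some
chamber $\Phi\cU$ would meet a shift of $\cU$ by $2k\neq0$. Then $\Phi\cO_x$ would be
the shift of a point by $2k$, contradicting Lemma \ref{lem:anchor}. Finally, $\cX$ is
connected by Proposition \ref{prop:cover}.
\end{proof}

\section{The homotopy type}\label{sec:contr}

From now on, $E=\bigoplus_{i\in I}\cO_{x_i}[b]$ with $b\geq0$. Let $Y^{<c}$ and
$Y^{\leq c}$ be the subsets of $Y$ defined by the height. They are open, by Lemma
\ref{lem:zariski}. Let $Y^*\subset Y^{\leq0}$ be the set where all stable factors of
$M_\sigma$ have class $\delta$. It is open by (S2).

An \emph{equivalence} will mean a weak homotopy equivalence. A \emph{partial
equivalence} is an equivalence onto a possibly empty union of components. We use the
following form of the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lu}.

\begin{itemize}
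\item[(SvK)] Let $p\mapsto U_p$ be an order-preserving map from a poset to the open
subsets of a space $T$. If $\{p:t\in U_p\}$ is contractible for each $t\in T$, then
$\operatorname{hocolim}U_p\to T$ is an equivalence.
\end{itemize}

\begin{lem}\label{lem:glue}
Let $Y'\subset Y$ be open. Let $Y''$ be the union of $Y'$ with the sets $\cR\cap Y$, for
a family of residues $\cR$. Suppose that each point of $Y''\setminus Y'$ lies in a
smallest member of the family, and that each inclusion $\cR\cap Y'\to\cR\cap Y$ is an
equivalence. Then $Y'\to Y''$ is an equivalence.
\end{lem}
\begin{proof}
Apply (SvK) to $Y'$ and the sets $Y'\cup(\cR\cap Y)$. The index poset, and the subposet
of each point, have a least element. Each of these open sets is equivalent to $Y'$, by
excision.
\end{proof}

\subsection{Folding}

\begin{lem}\label{lem:fold}
Let $y=y_0,\dots,y_m$ be a reduced path of capped cells of type $J$, with simple objects
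$S_j$. Any $\lambda\in\fh_J$ can be moved, by reflections in the $\beta(S_j)$, to some
$\lambda'$ with $\lambda'(S_j)\geq0$ for all $j$ and $h_y(\lambda')\leq h_y(\lambda)$.
\end{lem}
\begin{proof}
By induction, we may assume that $\lambda(S_j)\geq0$ for $j<m$ and $\lambda(S_m)<0$. Put
$S=S_m$, and let $\lambda'$ be the reflection of $\lambda$ in $\beta(S)$. Thus
\[
\lambda'(q)=\lambda(q)+(q\cdot\beta(S))\lambda(S),\qquad q\in\bR^J.
\]
Let $j<m$. If $\chi(S,S_j)\geq0$, then $\lambda'(S_j)\geq\lambda(S_j)\geq0$. Otherwise,
the affine root $v(S_j)-\chi(S,S_j)v(S)$ equals $v(S_l)$ for some $l<m$, by Lemma
\ref{lem:reduced}(b). Then $\lambda'(S_j)=\lambda(S_l)\geq0$.

By Lemmas \ref{lem:reduced}(c) and \ref{lem:support}, $h_y$ agrees with $h_z$ at
$\lambda$ and at $\lambda'$, where $z=y_{m-1}$. Let $Q=M_z/M'$ and
$q=\beta(Q)-P_\cR$, and put $k=\chi(S,Q)$. Then
$\lambda'(q)=\lambda(q)-k\lambda(S)$. If $k\leq0$, this is at most $\lambda(q)$.

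Suppose that $k>0$. Since $y_m$ is capped, $\Hom(Q,S)=0$. By Serre duality,
$\hom^0(S,Q)\geq k$. So $S^{\oplus k}\subset Q$, and $q-k\beta(S)\in\Pi_z$. In both cases
$\lambda'(q)\leq h_z(\lambda)$.
\end{proof}

\subsection{Residues of connected type}

In this subsection, $\cR$ is a residue whose type $J$ is nonempty and connected, and
$P=P_\cR$. We define an open set $\cL\subset\cR\cap Y$ in two cases.
\begin{itemize}
\item[(A)] If $P_i>0$ for $i\in J$, then $\cL$ is the set where $m_i(\sigma)<P_i$ for some
$i\in J\setminus J(\sigma)$.
\item[(B)] If $P=0$, then $\cL$ is the union of $\cR\cap Y^*$ with the set where
$m_i(\sigma)=0$ for some $i\in J\setminus J(\sigma)$.
\end{itemize}
We assume that one of these cases holds.

Let $\cH$ be the set of capped cells of type $J$ in $\cR$. Let $\cH'$ consist of those $y$
for which $V_y$ meets $\cL$. Every cell in $\cH\setminus\cH'$ is full.

Define a simplicial complex $\cN$ with vertex set $\cH$. A simplex is a finite set $\tau$,
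totally ordered by $\preceq$, such that $V_\tau=\bigcap_{y\in\tau}V_y$ is nonempty. By Lemma
\ref{lem:reduced}, the members of $\tau$ lie on a reduced path from the largest one, $y$, to
the smallest. Moreover, $V_\tau$ is the preimage in $V_y$ of the open convex cone
\[
\Gamma=\{\lambda\in\fh_J:\lambda(S_j)>0\text{ for all }j\},
\]
where the $S_j$ are the simple objects of that path.

\begin{lem}\label{lem:pieces}
If the largest vertex $y$ of $\tau$ lies in $\cH'$, then $\cL\cap V_\tau$ is nonempty and
contractible. In particular, if $y\in\cH'$ and $\mu_Sy$ is capped, then $\mu_Sy\in\cH'$.
\end{lem}
\begin{proof}
In case (B), let $M^J\in\cS_y$ be the summand of $M_y$ supported on $C_J$. If $M^J=0$, then
$V_y\subset Y^*$, and the claim is clear. So assume that $M^J\neq0$ in that case.

Put $\Delta=\{h_y<0\}$ in case (A), and $\Delta=\{h_y\leq0\}\setminus\{0\}$ in case (B). Call a
ray of the Weyl fan \emph{low} if it lies in $\Delta$. By Lemma \ref{lem:support},
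$\cL\cap V_y$ is the preimage of the union $\Sigma$ of the open stars of the low rays.

The set $\Sigma\cap\Gamma$ is equivalent to $\Sigma\cap\overline\Gamma$, being the interior of
this manifold with boundary. Both $\Sigma\cap\overline\Gamma$ and $\Delta\cap\overline\Gamma$
retract onto the union of the nonzero faces in $\overline\Gamma$ spanned by low rays. In each
face, the retraction shrinks the coordinates along the other rays. So it suffices to treat
$\Delta\cap\overline\Gamma$. This set is nonempty by Lemma \ref{lem:fold}. In case (A) it is
convex.

In case (B), it is a closed convex cone with the origin removed. So it is contractible unless
that cone is a linear subspace $\Theta$. Suppose that this happens. Then $\Theta$ is fixed
pointwise by the reflections in the $\beta(S_j)$. By Lemma \ref{lem:fold},
$\{h_y\leq0\}=\Theta$.

So $\Theta\neq0$ annihilates every quotient of $M^J$, hence every composition factor. These
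factors therefore form a proper subset of the simple objects. As $J$ is connected, their cycles
are linearly independent. Some $\lambda$ is then negative on all of them. This $\lambda$
satisfies $h_y(\lambda)\leq0$ but does not lie in $\Theta$, a contradiction.
\end{proof}

\begin{lem}\label{lem:rho}
Let $y\in\cH$ be full, and let $\cE\subset\cD_y$ be a class of objects containing $E$. Put
$\cF=\{F\in\cS_y:\Hom(\cE,F)=0\}$. There is a cell $\rho_\cE(y)\preceq y$ whose heart is
$\langle\cF[1],{}^\perp\cF\rangle$. Every reduced path from $y$ to a cell whose aisle contains
$\cE$ extends to a reduced path ending at $\rho_\cE(y)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:finite}, such a path extends to a maximal one. Let $z$ be its end and
$\cF'\subset\cF$ its torsion-free class. Suppose that $\cF'\neq\cF$. Taking a torsion part, we
find a nonzero $F\in\cF\cap\cA_z$. Let $S$ be a simple subobject of $F$ in $\cS_z$. Then
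$S\in\cS_y$ by Lemma \ref{lem:reduced}(a), and $\Hom(\cE,S)\subset\Hom(\cE,F)=0$. So the path can
be continued by $\mu_S$, a contradiction.
\end{proof}

\begin{lem}\label{lem:wf}
There is no infinite path in $\cH\setminus\cH'$.
\end{lem}
\begin{proof}
Suppose that $y_k=\mu_{S_k}y_{k-1}$, $k\geq1$, is such a path. Write $\rho_k$ for $\rho_\cE$ with
$\cE=\cD_{y_k}$. By Lemma \ref{lem:pieces}, any cell with a path to some $y_k$ lies in
$\cH\setminus\cH'$, so it is full.

We first claim the following. If $z$ has a path to $y_k$, and $z'\preceq z$ satisfies
$\cD_{y_k}\subset\cD_{z'}$, then $z'$ has a path to $y_k$. We use induction on the length of the
given path. For length zero, $z'=z$. Otherwise, let $z''$ be the cell after $z$ on the path. By
Lemma \ref{lem:rho}, both $z'$ and $z''$ are $\succeq\rho_k(z)$. The induction hypothesis for
$z''$ gives a path from $\rho_k(z)$ to $y_k$. This proves the claim.

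Put $z_0=y_0$. Suppose that $z_j$ has a path to $y_k$ for all large $k$. The cells $\rho_k(z_j)$
decrease with $k$ inside a finite set, so they stabilize at a cell $z_{j+1}$. By the claim,
$z_{j+1}$ also has a path to $y_k$ for all large $k$.

We have $\Hom^{\leq0}(\cD_{y_k},S_l)=0$ for $k\geq l$. Suppose that the lowest cohomology
$N=H^a_{z_j}(S_l)$ lies in degree $a\leq0$. Then $N\in\cS_{z_j}$, and $\Hom(\cD_{y_k},N)=0$ for
large $k$. So $N[1]\in\cA_{z_{j+1}}$, and the $z_{j+1}$-cohomology of $S_l$ lies in degrees
$\geq a+1$.

Next we bound the starting degree independently of $l$. As $S_l$ is spherical, its cohomology
sheaves are rigid, by Lemma \ref{lem:okada}(a). A nonzero sheaf of finite length is not rigid. So
the lowest cohomology sheaf, in degree $a$ say, has some $x_i$ in its support. Then
$\Hom^n(\cO_{x_i},S_l)\neq0$ for some $n\leq a+2$. Since $\Hom^{\leq0}(E,S_l)=0$, we get
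$a\geq-b-1$. As $\cX$ is connected, the slicing on $y_0$ is at finite distance from those on
$\cU$. So the $z_0$-cohomology of all the $S_l$ is uniformly bounded below.

Hence there is a $j$ such that every $S_l$ has $z_j$-cohomology only in positive degrees. But for
large $l$ we have $S_l\in\cD_{y_{l-1}}\subset\cD_{z_j}$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:local}
The inclusion $\cL\to\cR\cap Y$ is a partial equivalence.
\end{prop}
\begin{proof}
Let $\cN'\subset\cN$ be the full subcomplex on $\cH'$. Apply (SvK) to the sets $V_\tau$, indexed
by the simplices of $\cN$ under reverse inclusion. Apply it also to the sets $\cL\cap V_\tau$,
indexed by the simplices of $\cN'$. In both cases, the simplices whose open set contains a given
point form the order complex of the directed poset in Lemma \ref{lem:covered}. All the open sets
are contractible, by Lemma \ref{lem:pieces}. So our inclusion is equivalent to $\cN'\to\cN$.

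By Lemma \ref{lem:wf}, we can well-order $\cH\setminus\cH'$ so that $y'$ precedes $y$ whenever
$y'\prec y$. Add these vertices to $\cN'$ in that order. When $y$ is added, its link is spanned by
the capped cells $y'\prec y$. If $\rho_{\{E\}}(y)=y$, the link is empty. Otherwise, by Lemmas
\ref{lem:rho} and \ref{lem:reduced}, it is a cone with apex $\rho_{\{E\}}(y)$. So each step either
starts a new component or is a homotopy equivalence.
\end{proof}

\subsection{Contractibility}

\begin{prop}\label{prop:residue}
Let $\cR$ be a saturated residue, and let $c$ be the degree of $P_\cR$. If $c>0$, then
$\cR\cap Y^{<c}\to\cR\cap Y$ is an equivalence. If $c=0$, then $\cR\cap Y^*\to\cR\cap Y$ is an
equivalence.
\end{prop}
\begin{proof}
By Proposition \ref{prop:descent}, the smaller set meets every component of $\cR\cap Y$. So it
suffices to obtain a partial equivalence. This can be checked after pulling back to the universal
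cover of $\cR$.

Let $J_1,\dots,J_n$ be the connected components of the type $J$. Let $\Omega_a$ be the complement of
the complexified affine root hyperplanes of $J_a$. The universal cover of $\cR$ is the product of
$\prod_a\widetilde\Omega_a$ with a Euclidean space, which we suppress.

By (S2), moving the coordinates other than the $a$-th changes the truncations of $E$ only by objects
supported on the other curves $C_{J_{a'}}$. So the restrictions of the objects $H^j_\sigma(E)$ to a
neighbourhood of $C_{J_a}$ depend only on the $a$-th coordinate. The same holds for the numbers $m_i$
with $i\in J_a$. We may assume that $\cR\cap Y\neq\emptyset$. Its preimage is then a product
$\prod_aY_a$. Fixing the other coordinates at a point of a capped chamber identifies
$\widetilde\Omega_a$, up to a Euclidean factor, with the universal cover of a residue $\cR_a$ of type
$J_a$. Under this identification, $Y_a$ is the preimage of $\cR_a\cap Y$.

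Suppose that $c>0$. By Lemma \ref{lem:zariski}, the preimage of $Y^{<c}$ is the union of the sets
$\cL_a\times\prod_{a'\neq a}Y_{a'}$. Here $\cL_a$ is empty if $P_\cR$ vanishes on $J_a$. Otherwise it
is the preimage of the set $\cL$ of case (A) for $\cR_a$. By Proposition \ref{prop:local}, on each
component of $\prod_aY_a$, each of these sets is empty or equivalent to that component. The same is
true of their intersections, hence of their union.

Suppose that $c=0$. We use induction on $|J|$. If $J=\emptyset$, the two sets coincide. In general,
the preimage of $Y^*$ is a product $\prod_aY_a^*$. Fixing coordinates at a point of a chamber in
$Y^*$, we may assume that $P_{\cR_a}=0$ for all $a$. So the induction hypothesis settles the case
$n>1$.

Let $n=1$, and let $\cL$ be as in case (B). It is the union of $\cR\cap Y^*$ with the sets
$\cR'\cap Y$, where $\cR'\subsetneq\cR$ runs over the residues with $P_{\cR'}=0$. By Lemmas
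\ref{lem:zariski} and \ref{lem:glue} and the induction hypothesis, $\cR\cap Y^*\to\cL$ is an
equivalence. Now Proposition \ref{prop:local} applies.
\end{proof}

\begin{rmk}
Suppose that all the $C_i$ are $(-2)$-curves. Then $\Omega$ is the hyperplane complement in van der
Lek's $K(\pi,1)$ conjecture for the corresponding extended Coxeter group. Its asphericity was proved
for definite $C$ in \cite{PS}, and for cycles of rational curves in \cite{DA}. Neither result is used
below.
\end{rmk}

\begin{thm}\label{thm:main}
$\Stab(\cT)$ is contractible. It is the product of $\bC$ with the universal cover of $\Omega$.
\end{thm}
\begin{proof}
Write $Y_b$ and $Y_b^*$ to show the dependence on $b$. Fix a height $c$, and consider the saturated
residues whose cycle has degree $c$. By Lemma \ref{lem:zariski} and Proposition \ref{prop:residue},
Lemma \ref{lem:glue} applies to this family. It shows that $Y_b^*\to Y_b^{\leq0}$ is an equivalence,
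and that $Y_b^{<c}\to Y_b^{\leq c}$ is one for $c>0$. The heights are discrete, so $Y_b^*\to Y_b$ is an
equivalence.

Let $\sigma\in Y_b^*$, and let $w$ be any chamber in the fan of its cell. Then $M_w=M_\sigma$ and
$P(w)=0$. By Proposition \ref{prop:descent} for the residue $w$, the object $M_w$ is a direct summand
of $E$.

If $b>0$, Lemma \ref{lem:summand} gives $M_\sigma=0$. Thus $Y_b^*=Y_{b-1}$. If $b=0$, it shows that all
$\cO_{x_i}$ are stable of phase $1$ on $w$. Then $w=\cU$, by Lemma \ref{lem:allpoints}. As this holds
for every chamber of the fan, $\sigma\in\cU$. Thus $Y_0^*=\cU$.

So all the inclusions $\cU\subset Y_0\subset Y_1\subset\cdots$ are equivalences. The union of these open
sets is $\cX$, and $\cU$ is convex by Lemma \ref{lem:geom}. Hence the manifold $\cX$ is contractible.
By Proposition \ref{prop:cover}, it is the universal cover of $\Omega$. Theorem \ref{thm:connected}
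completes the proof.
\end{proof}

\begin{thebibliography}{IUU}
\bibitem[AP]{AP} D. Abramovich and A. Polishchuk, Sheaves of $t$-structures and valuative criteria
for stable complexes, J. Reine Angew. Math. 590 (2006).
\bibitem[BDL]{BDL} A. Bapat, A. Deopurkar and A. Licata, Spherical objects and stability conditions
on 2-Calabi--Yau quiver categories, arXiv:2108.09155.
\bibitem[Ba]{Ba} T. Bauer, A simple proof for the existence of Zariski decompositions on surfaces,
J. Algebraic Geom. 18 (2009).
\bibitem[BB]{BB} A. Bayer and T. Bridgeland, Derived automorphism groups of K3 surfaces of Picard
rank 1, Duke Math. J. 166 (2017).
\bibitem[Be]{Be} M. Bestvina, Non-positively curved aspects of Artin groups of finite type, Geom.
Topol. 3 (1999).
\bibitem[BT]{BT} C. Brav and H. Thomas, Braid groups and Kleinian singularities, Math. Ann. 351
(2011).
\bibitem[Br1]{Br1} T. Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166
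(2007).
\bibitem[Br2]{Br2} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).
\bibitem[Br3]{Br3} T. Bridgeland, Stability conditions and Kleinian singularities, Int. Math. Res.
Not. (2009).
\bibitem[DA]{DA} The $K(\pi,1)$ conjecture for double affine Artin groups of types $A$ and $C$,
arXiv:2612.22192.
\bibitem[FLL]{FLL} Y.-W. Fan, T.-J. Lee and C. Li, Contractibility of stability spaces of K3
categories I: A convexity criterion, arXiv:2612.42107.
\bibitem[Fib]{Fib} Contractibility of stability manifolds of surfaces fibered over curves of positive
genus, arXiv:2612.23461.
\bibitem[Hu]{Hu} J. Humphreys, Reflection groups and Coxeter groups, Cambridge University Press, 1990.
\bibitem[Ik1]{Ik1} A. Ikeda, Stability conditions for preprojective algebras and root systems of
Kac--Moody Lie algebras, arXiv:1402.1392.
\bibitem[Ik2]{Ik2} A. Ikeda, Mass growth of objects and categorical entropy, Nagoya Math. J. 244
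(2021).
\bibitem[IUU]{IUU} A. Ishii, K. Ueda and H. Uehara, Stability conditions on $A_n$-singularities,
J. Differential Geom. 84 (2010).
\bibitem[Ka]{Ka} T. Karube, Stability conditions on degenerated elliptic curves, arXiv:2301.09453.
\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties,
Ann. of Math. 101 (1975).
\bibitem[Lu]{Lu} J. Lurie, Higher Algebra, 2017.
\bibitem[No]{No} A. Nordskova, Disconnected $\Stab(X)$ and infinitely many braid group orbits,
arXiv:2607.25391.
\bibitem[Ok]{Ok} S. Okada, On stability manifolds of Calabi--Yau surfaces, arXiv:math/0608361.
\bibitem[OA]{OA} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture, preprint, September
2026, github.com/openai/math.
\bibitem[Ou]{Ou} G. Ouchi, Connected components of spaces of stability conditions on twisted K3
surfaces, arXiv:2612.44494.
\bibitem[PS]{PS} G. Paolini and M. Salvetti, Proof of the $K(\pi,1)$ conjecture for affine Artin
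groups, Invent. Math. 224 (2021).
\bibitem[ST]{ST} P. Seidel and R. Thomas, Braid group actions on derived categories of coherent
sheaves, Duke Math. J. 108 (2001).
\bibitem[Th]{Th} R. Thomas, Stability conditions and the braid group, Comm. Anal. Geom. 14 (2006).
\end{thebibliography}

\end{document}
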